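\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\title[The nef cone of a symmetric square]{THE NEF CONE OF THE SYMMETRIC SQUARE OF A VERY GENERAL CURVE}
\author{Claude}
\date{Autonomous unpublished manuscript}

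\begin{abstract}
Let $C$ be a very general complex curve of genus $g$. The nef cone of its symmetric square is determined by a single number $\tau(C)\geq\sqrt g$, and equality has been conjectured for all $g\geq4$. After the proof of Nagata's conjecture, the genera $5,6,7,8$ remained open.

We settle these four cases, which completes the proof of the conjecture. Consequently, for every $g\geq 4$ the diagonal is the only curve of negative self-intersection on the symmetric square. We also prove the companion conjecture of Ross on Seshadri constants. The main step is an interpolation theorem with two different multiplicities on an abelian surface, obtained from an electrical flow on a graph of genus two.
\end{abstract}

\maketitle

\section{Introduction}

Take a smooth complex projective curve $C$ of genus $g$ and its symmetric square $C^{(2)}$. Denote by $x$ the numerical class of the curve $\{p+q\mid q\in C\}$ and by $\delta$ the class of the diagonal. For a real number $t$ put
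\begin{equation}
\label{eq_L}
L_t=(t+1)x-\tfrac12\delta,\qquad\text{so that}\qquad L_t^2=t^2-g.
\end{equation}
For which $t$ is this class nef? The smallest such $t$ is denoted by $\tau(C)$. For a very general curve of genus $g\geq 2$ this number determines the whole nef cone of $C^{(2)}$.

By \eqref{eq_L} we have $\tau(C)\geq\sqrt g$. A conjecture which goes back to Kouvidakis \cite{kouvidakis}, and is stated in \cite[Conjecture 1.1]{ross}, predicts that
\begin{equation}
\label{eq_main}
\tau(C)=\sqrt g\qquad\text{for a very general curve $C$ of genus $g\geq 4$.}
\end{equation}
The bound on the genus is necessary, since the values in genus $2$ and $3$ are $2$ and $9/5$.

If $C$ degenerates to a rational curve with $g$ nodes, then \eqref{eq_main} turns into Nagata's inequality for $g$ points of the plane \cite{ck,ross}. That inequality is classical for $g=4,9$, and it has recently been proved for $g\geq10$ \cite{openai}. For $g=5,6,7,8$ it is false, and in these genera \eqref{eq_main} has remained open. Here we prove \eqref{eq_main} in these four cases; see Theorem~\ref{th_square} and Corollary~\ref{cor_cone} in Section~\ref{sec_statements}.

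We stop the degeneration at genus two instead of genus zero. The symmetric square then becomes a blown-up abelian surface with principal polarization $\theta$, and we have to show that the class
\begin{equation}
\label{eq_abelian}
(\sqrt g-1)\,\theta-(\sqrt g-2)E_0-E_1-\dots-E_{g-2}
\end{equation}
is nef. It involves two different multiplicities. We let the theta divisor degenerate to a curve whose dual graph has two independent cycles, and send the two groups of points to two different components. A minimum principle on the graph shows that, on at least one of these components, the Newton polygon of any section lies in a prescribed triangle. The currents of a flow on the graph control the shapes of both triangles (Figure~\ref{fig_flow}), and we choose them so that neither triangle can accommodate its points.

\begin{figure}[htb]
\begin{center}
\begin{tikzpicture}[>=stealth,scale=1.05]
\node[circle,draw,inner sep=2pt] (A) at (0,0) {$A$};
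\node[circle,draw,inner sep=2pt] (B) at (6,0) {$B$};
\node[circle,draw,fill=gray!25,inner sep=2.5pt] (u) at (3,1.6) {$u$};
\node[circle,draw,fill=gray!25,inner sep=2.2pt] (w) at (3,-1.6) {$w$};
\draw[->,thick] (A)--node[above left]{$\mu$}(u);
\draw[->,thick] (u)--node[above right]{$\mu-\mu^2$}(B);
\draw[->,thick] (A)--node[above]{$1-\mu-a$}(B);
\draw[->,thick] (A)--node[below left]{$a$}(w);
\draw[->,thick] (B)--node[below right]{$2-\mu^2-a$}(w);
\end{tikzpicture}
\end{center}
\caption{Each arrow stands for a path and is labelled by its current. The vertices $A$ and $B$ emit one unit each. The vertex $u$ absorbs $\mu^2$ and receives one point, while $w$ absorbs $2-\mu^2$ and receives all the other points.}
\label{fig_flow}
\end{figure}

Earlier work gave \eqref{eq_main} when $g$ is a square \cite{kouvidakis}, and upper bounds otherwise. In genus five, Ross \cite{ross} obtained $\tau\leq 16/7$. The best bounds for $g=5,6,7,8$ were
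\[
\tfrac94,\qquad \tfrac{32}{13},\qquad \tfrac{77}{29},\qquad \tfrac{17}{6},
\]
see Bastianelli \cite{bast1,bast2}. Our proof for these genera does not use Nagata's inequality, but it borrows from \cite{openai} the passage to a normal bundle and the idea of shearing a triangle of exponents by a real parameter; see also the expositions \cite{tevelev,ito}. Bruce \cite{bruce} produced this shear from a semistable model whose dual graph is one cycle, with all the points on one component. The new ingredients here are the reduction to \eqref{eq_abelian} and Lemma~\ref{lem_flow}, which treats several components at once.

\section{Preliminaries}
\label{sec_prelim}

\subsection{Symmetric squares and nef classes}
Let $f_1,f_2$ be the classes of the fibers of the two projections of $C\times C$, and let $\Delta$ be the diagonal. Under the double cover $C\times C\to C^{(2)}$, the class $L_t$ pulls back to $(t+1)(f_1+f_2)-\Delta$. We use the same letter for a class and for its pull-back to a blow-up. ``Very general'' means outside a countable union of proper closed subsets.

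We need two standard facts.

\begin{lemma}
\label{lem_general}
Let $\mathcal Y\to S$ be a surjective projective morphism of irreducible complex varieties. If an $\RR$-Cartier divisor $\mathcal L$ on $\mathcal Y$ is nef on one fiber, then it is nef on a very general fiber.
\end{lemma}

\begin{proof}
Write $\mathcal L$ as a limit of $\QQ$-divisors $\mathcal L_k$ with $\mathcal L_k-\mathcal L$ relatively ample. Each $\mathcal L_k$ is ample on the given fiber, hence on all fibers over a non-empty open subset of $S$ \cite[Theorem 1.2.17]{laz}. Intersect these open subsets.
\end{proof}

\begin{lemma}
\label{lem_big}
Let $N$ be a real class on a smooth projective surface, with $N^2=0$ and $N\cdot H>0$ for some nef class $H$. If $N$ is not nef, then $N$ is big.
\end{lemma}

\begin{proof}
Take a curve $Z$ with $N\cdot Z<0$. For small $\varepsilon>0$ the class $N-\varepsilon Z$ has positive square and positive intersection with $H$. It is big by the Riemann--Roch theorem, and therefore so is $N$.
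\end{proof}

\subsection{Curves of genus two}
\label{sec_two}
Let $D$ be a smooth projective curve of genus two over a field of characteristic zero. Denote by $T_D^\times$ the total space of its tangent bundle with the zero section removed. A section of $K_D^j$ is a function on the surface $T_D^\times$, homogeneous of degree $j$ on the fibers.

\begin{defi}
We denote by $R_n(D)$ the space $\bigoplus_{j=0}^nH^0(D,K_D^j)$ of functions on $T_D^\times$.
\end{defi}

The canonical ring of $D$ has generators $X_0,X_1,Y$ of degrees $1,1,3$ and one relation $Y^2=F(X_0,X_1)$, where $F$ is a square-free binary sextic. Thus
\begin{equation}
\label{eq_cone}
T_D^\times=\{Y^2=F(X_0,X_1)\}\setminus\{0\}\subset\mathbb A^3,
\end{equation}
and the monomials $X_0^iX_1^jY^e$ with $e\in\{0,1\}$ and $i+j+3e\leq n$ form a basis of $R_n(D)$ for every $F$.

Now let $D$ be a complex curve, $J=\Pic^0(D)$, and let $\theta$ be the class of a theta divisor $\Theta\cong D$. The map $p+q\mapsto\OO_D(p+q)\otimes K_D^{-1}$ identifies $D^{(2)}$ with the blow-up of $J$ at the origin. Its exceptional curve is $E_0=|K_D|$, and $\theta=x+E_0$. The preimage in $D\times D$ of the diagonal of $\PP^1\times\PP^1$ is the sum of $\Delta$ and the graph of the hyperelliptic involution, whence $E_0=2x-\frac12\delta$. Therefore
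\begin{equation}
\label{eq_LJ}
L_t=(t-1)\theta-(t-2)E_0\qquad\text{on }D^{(2)}.
\end{equation}

\subsection{Regular models and initial forms}
\label{sec_models}
Put $\Lambda=\CC[[\varpi]]$ and $\KK=\CC((\varpi))$. Let $G$ be a finite connected graph with first Betti number two, without loops or multiple edges. We write $v'\sim v$ for adjacent vertices and $\deg v$ for the valence of $v$.

By \cite[Appendix B]{baker}, there is a regular scheme $\mathcal D$, proper and flat over $\Lambda$, with the following properties. Its generic fiber $D$ is a smooth geometrically connected curve of genus two. Its special fiber is a reduced nodal curve with dual graph $G$, and all the components $X_v$ of this fiber are isomorphic to $\PP^1$.

Let $\omega$ be the relative dualizing sheaf. Its restriction to $X_v$ is the sheaf of differentials with at most simple poles at the nodes, and has degree $\deg v-2$.

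Take a non-zero $f=\sum_j f_j\in R_n(D)$. In what follows, $j$ runs over the indices with $f_j\neq0$. As a rational section of $\omega^j$, the term $f_j$ has divisor $H_j+\sum_v\nu_j(v)X_v$, where $H_j$ is effective and horizontal, and $\nu_j(v)\in\ZZ$. The restriction of $\varpi^{-\nu_j(v)}f_j$ to $X_v$ is a non-zero rational section of $\omega^j|_{X_v}$ with divisor
\begin{equation}
\label{eq_divisor}
H_j|_{X_v}+\sum_{v'\sim v}\bigl(\nu_j(v')-\nu_j(v)\bigr)\,[X_v\cap X_{v'}].
\end{equation}
Taking degrees, we get
\begin{equation}
\label{eq_slopes}
\sum_{v'\sim v}\bigl(\nu_j(v')-\nu_j(v)\bigr)\leq j(\deg v-2).
\end{equation}

Let $v$ be a vertex of valence two, with neighbors $v_0$ and $v_\infty$. Choose a coordinate $z$ on $X_v$ which equals $0$ on $X_{v_0}$ and $\infty$ on $X_{v_\infty}$. Then $dz/z$ generates $\omega|_{X_v}$ at every point, including the nodes. By \eqref{eq_divisor}, the restriction of $\varpi^{-\nu_j(v)}f_j$ to $X_v$ is $\varphi_j(z)(dz/z)^j$ for a non-zero Laurent polynomial $\varphi_j$.

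\begin{defi}
\label{def_initial}
Given a real function $V$ on the vertices of $G$, put $\nu(v)=\min_j(\nu_j(v)+jV(v))$ for each vertex $v$. If $\deg v=2$, the {\it initial form} of $f$ at $v$ is the non-zero Laurent polynomial
\[
\init_vf=\sum_{j:\ \nu_j(v)+jV(v)=\nu(v)}\varphi_j(z)\,y^j .
\]
\end{defi}

\begin{lemma}[cf.\ \cite{bruce}]
\label{lem_lift}
Suppose that $\deg v=2$ and $V(v)\in\ZZ$. For each $(c,d)\in(\CC^*)^2$ there is a $\KK$-point $q$ of $T_D^\times$, whose image in $D$ specializes to $c\in X_v$, such that
\[
\mult_{(c,d)}(\init_vf)\geq\mult_q(f)\qquad\text{for all non-zero } f\in R_n(D).
\]
\end{lemma}

\begin{proof}
The scheme $\mathcal D$ is smooth over $\Lambda$ at $c$. Lift $z$ to a unit $\tilde z$ of $\OO_{\mathcal D,c}$. The completion of this ring is $\Lambda[[\tilde z-c]]$, and $d\tilde z/\tilde z$ generates $\omega$ at $c$. Use $y=\varpi^{-V(v)}d\tilde z/\tilde z$ as a fiber coordinate on $T_D^\times$, and define $q$ by $\tilde z=c$, $y=d$.

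We have $f_j=\varpi^{\nu_j(v)+jV(v)}\tilde\varphi_jy^j$, where $\tilde\varphi_j\in\OO_{\mathcal D,c}$ reduces to $\varphi_j$. Hence the Taylor series of $\varpi^{-\nu(v)}f$ at $q$ lies in $\Lambda[[\tilde z-c,y-d]]$, and its reduction modulo $\varpi$ is the Taylor series of $\init_vf$ at $(c,d)$.
\end{proof}

\section{Statements of the theorems}
\label{sec_statements}

\subsection{Symmetric squares}

\begin{theo}[Symmetric squares]
\label{th_square}
Let $g\geq2$ and $s\geq0$ be integers with $g+s\geq4$. Let $C$ be a very general complex curve of genus $g$, and blow up $s$ very general points of $C^{(2)}$, with exceptional curves $E_1,\dots,E_s$. Then the class
\[
L_{\sqrt{g+s}}-E_1-\dots-E_s,
\]
whose square is zero, is nef.
\end{theo}

The new cases are $5\leq g+s\leq8$. The others follow from Nagata's inequality by the known degeneration argument.

\begin{cor}
\label{cor_cone}
Let $C$ be a very general curve of genus $g\geq4$. Then $\tau(C)=\sqrt g$, and the nef cone of $C^{(2)}$ is spanned by
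\[
(\sqrt g+1)x-\tfrac12\delta\qquad\text{and}\qquad(g-1)x+\tfrac12\delta .
\]
The diagonal is the only irreducible curve on $C^{(2)}$ with negative self-intersection.
\end{cor}

\begin{proof}
The classes $x,\delta$ span the real N\'eron--Severi space \cite{kouvidakis}. The first displayed class is nef of square zero, by Theorem~\ref{th_square} with $s=0$. The second class is nef, since on $C\times C$ it becomes the pull-back of a theta divisor under the difference map, and it is orthogonal to $\delta$. So both classes lie on the boundary of the nef cone. Dually, the pseudoeffective cone is spanned by $L_{\sqrt g}$ and $\delta$. An irreducible curve other than the diagonal meets both of these non-negatively, so it is nef.
\end{proof}

The case $s=1$ of Theorem~\ref{th_square} proves \cite[Conjecture 1.3]{ross}.

\begin{cor}
Let $C$ be a very general curve of genus $g\geq4$. The Seshadri constant of $L=L_{\sqrt{g+1}}$ at a very general point of $C^{(2)}$ has the largest possible value $\sqrt{L^2}=1$. \qed
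\end{cor}

\subsection{Abelian surfaces}
We write $\{\alpha\}\in[0,1)$ for the fractional part of $\alpha\in\RR$.

\begin{defi}
\label{def_tuned}
Let $r$ be a positive integer and let $\lambda,\mu\in(0,1)$. The triple $(r,\lambda,\mu)$ is {\it tuned} if $\mu^2+r\lambda^2=2$ and at least one of the numbers $\{r\lambda\}$, $\{r\lambda^2-r\lambda\}$ lies in the open interval $(0,1-\mu)$.
\end{defi}

\begin{theo}[Abelian surfaces]
\label{th_abelian}
Let $(r,\lambda,\mu)$ be tuned, and let $J$ be the Jacobian of a very general complex curve of genus two. On the blow-up of $J$ at very general points $p_0,\dots,p_r$, the class
\[
\theta-\mu E_0-\lambda(E_1+\dots+E_r)
\]
is nef.
\end{theo}

\begin{ex}
\label{ex_four}
For $r=3,4,5,6$ put $t=\sqrt{r+2}$, $\lambda=\frac1{t-1}$ and $\mu=\frac{t-2}{t-1}$. Then $1-\mu=\lambda$ and
\[
\mu^2+r\lambda^2=\frac{(t-2)^2+t^2-2}{(t-1)^2}=2.
\]
The following table shows that all four triples are tuned.
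\[
\begin{array}{c|l|l}
r&\lambda=1-\mu&\text{a fractional part in }(0,1-\mu)\\ \hline
3&(1+\sqrt5)/4=0.809\ldots&\{3\lambda\}=0.427\ldots\\
4&(1+\sqrt6)/5=0.689\ldots&\{4\lambda^2-4\lambda\}=0.144\ldots\\
5&(1+\sqrt7)/6=0.607\ldots&\{5\lambda\}=0.038\ldots\\
6&(1+\sqrt8)/7=0.546\ldots&\{6\lambda\}=0.281\ldots
\end{array}
\]
\end{ex}

\section{Two lemmata on Newton polygons}
\label{sec_lemmata}

\subsection{Multiple points on a line}
We represent a monomial $z^iy^j$ by the point $(i,j)$. For a triangle $T\subset\RR^2$, let $W(T)$ be the length of its projection to the horizontal axis, and let $\ell(T)=2\area(T)/W(T)$ be the length of its longest vertical chord.

The next lemma is a form of the interpolation statement used in \cite{openai,tevelev,bruce}. We prove it by dividing by the highest possible power of $y-1$, as is done for one point in \cite[Section 2.3]{kalinin}.

\begin{lemma}
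\label{lem_triangle}
Let $\varphi(z,y)$ be a non-zero Laurent polynomial whose Newton polygon lies in a triangle $T$. Suppose that $\varphi$ has multiplicity at least $m$ at $r$ distinct points $(c_1,1),\dots,(c_r,1)$ of $(\CC^*)^2$. Then $W(T)\geq rm$ or $\ell(T)\geq m$.
\end{lemma}

\begin{proof}
Suppose that $W=W(T)<rm$ and $\ell=\ell(T)<m$. Write $\varphi=(y-1)^e\psi$ with $\psi(z,1)\neq0$. If $z^i$ occurs in $\psi(z,1)$, then the coefficient of $z^i$ in $\varphi$ is a non-zero multiple of $(y-1)^e$. Hence the vertical chord of $T$ over $i$ has length at least $e$. It follows that $e\leq\ell<m$. Since $T$ is a triangle, all such $i$ lie in an interval of length $W(1-e/\ell)$.

On the other hand, $\psi(z,1)$ vanishes to order at least $m-e$ at each of $c_1,\dots,c_r$. So
\[
r(m-e)\leq W\Bigl(1-\frac e\ell\Bigr)\leq W\Bigl(1-\frac em\Bigr)<r(m-e),
\]
a contradiction.
\end{proof}

\begin{defi}
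For real $a,b$ with $a+b>0$, let $T(a,b)$ be the triangle with vertices $(0,0)$, $(-a,1)$, $(b,1)$.
\end{defi}

For $k\in\ZZ$, the substitution $y\mapsto z^ky$ acts on exponents by a shear, which takes $T(a,b)$ to $T(a-k,b+k)$.

\begin{ex}
\label{ex_triangles}
Let $0<\lambda<1$. The triangle $T(r\lambda,r\lambda^2-r\lambda)$ and its mirror image $T(r\lambda^2-r\lambda,r\lambda)$ have $W=r\lambda$ and $\ell=\lambda$. In particular, $T(\mu,\mu^2-\mu)$ has $W=\ell=\mu$ for $0<\mu<1$.
\end{ex}

\subsection{A minimum principle}
We keep the notation of Section~\ref{sec_models}.

\begin{defi}
\label{def_potential}
Let $U$ be a non-empty set of vertices of valence two. A real function $V$ on the vertices of $G$ is a {\it potential with sinks $U$} if
\begin{equation}
\label{eq_kirchhoff}
\sum_{v'\sim v}\bigl(V(v)-V(v')\bigr)=\deg v-2\qquad\text{for all }v\notin U,
\end{equation}
and if for each $v\in U$ the incoming currents $a_v=V(v_0)-V(v)$ and $b_v=V(v_\infty)-V(v)$ have positive sum.
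\end{defi}

\begin{lemma}
\label{lem_flow}
Let $V$ be a potential with sinks $U$. For every non-zero $f\in R_n(D)$ there is a vertex $v\in U$ such that the Newton polygon of $\init_vf$ lies in $n\cdot T(a_v,b_v)$.
\end{lemma}

\begin{proof}
Consider the function $\nu$ of Definition~\ref{def_initial}. Let $v\notin U$, and let $j$ attain the minimum which defines $\nu(v)$. By \eqref{eq_slopes} and \eqref{eq_kirchhoff},
\[
\sum_{v'\sim v}\bigl(\nu(v')-\nu(v)\bigr)\leq\sum_{v'\sim v}\bigl(\nu_j(v')-\nu_j(v)\bigr)+j\sum_{v'\sim v}\bigl(V(v')-V(v)\bigr)\leq0.
\]
So, if $\nu$ takes its least value at a vertex outside $U$, then it takes the same value at all the neighbors of that vertex. Since $G$ is connected, $\nu$ takes its least value at some $v\in U$.

Fix this $v$, and let $\varphi_j(z)y^j$ be a term of $\init_vf$. For both neighbors $v'$ of $v$ we have
\[
\nu_j(v')+jV(v')\geq\nu(v')\geq\nu(v)=\nu_j(v)+jV(v).
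\]
By \eqref{eq_divisor}, the order of $\varphi_j$ is therefore at least $-ja_v$ at $z=0$, and at least $-jb_v$ at $z=\infty$. Thus all the exponents of $\varphi_j$ lie in $[-ja_v,jb_v]$. As $0\leq j\leq n$, the lemma follows.
\end{proof}

\section{The proofs of the theorems}
\label{sec_proofs}

We first solve an interpolation problem on $T_D^\times$. Then we transfer it to the Jacobian, and finally to curves of higher genus.

\subsection{Interpolation on the tangent bundle}

\begin{prop}
\label{prop_tangent}
Let $(r,\lambda,\mu)$ be tuned, and let $n,m_0,m$ be positive integers with
\begin{equation}
\label{eq_excess}
m_0>\mu n,\qquad m>\lambda n.
\end{equation}
For a general complex curve $D$ of genus two there are points $q_0,\dots,q_r\in T_D^\times$, lying over distinct points of $D$, such that no non-zero $f\in R_n(D)$ satisfies
\begin{equation}
\label{eq_conditions}
\mult_{q_0}f\geq m_0,\qquad\mult_{q_i}f\geq m\quad(i=1,\dots,r).
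\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq_cone}, the collections $(F,q_0,\dots,q_r)$ with the $q_i$ over distinct points of $D$ form a complex variety, smooth over the space of square-free sextics. The required property is the injectivity of a map from a trivial vector bundle to a bundle of jets, so it defines an open subset. The image of this subset in the space of sextics is open. It is therefore enough to show that the subset is not empty, and we do so by finding a $\KK$-point of it.

{\it The currents.} Let $a\in(0,1-\mu)$ be one of the fractional parts in Definition~\ref{def_tuned}. Since $2-\mu^2=r\lambda^2$, there is an integer $k$ such that
\[
T_w=T(a-k,\ 2-\mu^2-a+k)
\]
is $T(r\lambda,r\lambda^2-r\lambda)$ or $T(r\lambda^2-r\lambda,r\lambda)$. Put $T_u=T(\mu,\mu^2-\mu)$. Example~\ref{ex_triangles} and \eqref{eq_excess} give
\begin{equation}
\label{eq_small}
W(nT_u)<m_0,\quad\ell(nT_u)<m_0,\qquad W(nT_w)<rm,\quad\ell(nT_w)<m.
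\end{equation}
With $k$ fixed, the inequalities \eqref{eq_small}, $0<\mu<1$ and $0<a<1-\mu$ are open conditions on $(\mu,a)$, and nothing else about $\mu$ and $a$ is used below. So we may replace $\mu$ and $a$ by nearby rational numbers.

{\it The graph.} Take four vertices $A,u,B,w$ and a positive integer $M$, and set
\[
V(A)=3M,\qquad V(u)=2M,\qquad V(B)=M,\qquad V(w)=0.
\]
Join these vertices by five paths, as in Figure~\ref{fig_flow}:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|ccccc}
\text{path}&Au&uB&AB&Aw&Bw\\ \hline
\text{current}&\mu&\mu-\mu^2&1-\mu-a&a&2-\mu^2-a\\
\text{number of edges}&\frac M\mu&\frac M{\mu-\mu^2}&\frac{2M}{1-\mu-a}&\frac{3M}a&\frac M{2-\mu^2-a}
\end{array}
\]
The currents are positive rational numbers, so we can choose $M$ for which the last row consists of positive integers. The resulting graph $G$ has first Betti number two. The vertices $A,B$ have valence three, and all the others have valence two.

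Extend $V$ linearly along each path. Its drop along an edge is then the current of that path. Equation \eqref{eq_kirchhoff} is clear at the interior vertices of the paths. At $A$ and $B$ it reads
\[
\mu+(1-\mu-a)+a=1,\qquad(2-\mu^2-a)-(\mu-\mu^2)-(1-\mu-a)=1.
\]
Let $u_0$ and $w_0$ be the neighbors of $u$ and $w$ on the paths coming from $A$. Then
\[
(a_u,b_u)=(\mu,\ \mu^2-\mu),\qquad(a_w,b_w)=(a,\ 2-\mu^2-a),
\]
so $V$ is a potential with sinks $\{u,w\}$. Let $D$ be a curve over $\KK$ associated with $G$ as in Section~\ref{sec_models}.

{\it The points.} Both $V(u)$ and $V(w)$ are integers, so Lemma~\ref{lem_lift} applies at these vertices. Let $q_0$ be the point which it gives for $u$ and $(1,1)$. Choose distinct $c_1,\dots,c_r\in\CC^*$, and let $q_i$ be the point which it gives for $w$ and $(c_i,c_i^k)$. The images of $q_0,\dots,q_r$ in $D$ are distinct, because their specializations are.

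Suppose that a non-zero $f\in R_n(D)$ satisfies \eqref{eq_conditions}. Then $\init_uf$ has multiplicity at least $m_0$ at $(1,1)$, and $(\init_wf)(z,z^ky)$ has multiplicity at least $m$ at each point $(c_i,1)$. By Lemma~\ref{lem_flow}, the Newton polygon of the first polynomial lies in $nT_u$, or that of the second lies in $nT_w$. In either case Lemma~\ref{lem_triangle} contradicts \eqref{eq_small}.
\end{proof}

\subsection{Proof of the theorem for abelian surfaces}
There are countably many triples $(n,m_0,m)$ satisfying \eqref{eq_excess}. Hence Proposition~\ref{prop_tangent} holds for all of them on a very general curve $D$. Fix such a curve, and let $J$ be its Jacobian.

\begin{lemma}
\label{lem_jacobian}
Suppose that \eqref{eq_excess} holds. For general $p_0,\dots,p_r\in J$, no non-zero section of $\OO_J(n\Theta)$ has multiplicity at least $m_0$ at $p_0$ and at least $m$ at each of $p_1,\dots,p_r$.
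\end{lemma}

\begin{proof}
The property is Zariski open, so we need only one configuration of distinct points. We identify $\Theta$ with $D$ and, by adjunction, $\OO_J(\Theta)|_\Theta$ with $K_D$. Let $\vartheta$ be the section of $\OO_J(\Theta)$ which defines $\Theta$.

Regard $H^0(J,\OO_J(n\Theta))$ as the space of functions with a pole of order at most $n$ along $\Theta$, and choose a basis adapted to the order of the pole. It consists of functions $\sigma_\alpha=s_\alpha/\vartheta^{j_\alpha}$, where $0\leq j_\alpha\leq n$ and $s_\alpha\in H^0(J,\OO_J(j_\alpha\Theta))$. The restrictions $s_\alpha|_\Theta\in H^0(D,K_D^{j_\alpha})$ are linearly independent in $R_n(D)$.

Take $q_0,\dots,q_r$ as in Proposition~\ref{prop_tangent}. Near the image of $q_i$ in $\Theta$, choose a generator $\eta$ of $\OO_J(\Theta)$ and analytic coordinates $(z,\xi)$ on $J$ with $\xi=\vartheta/\eta$. Write $s_\alpha=h_\alpha(z,\xi)\eta^{j_\alpha}$. Then $y=\eta|_\Theta$ is a fiber coordinate on $T_D^\times$, and $q_i=(z_i,y_i)$ with $y_i\neq0$. For small $\varepsilon\neq0$, the substitution $\xi=\varepsilon/y$ identifies a neighborhood of $q_i$ with a neighborhood of the point $p_i(\varepsilon)=(z_i,\varepsilon/y_i)$ in $J\setminus\Theta$. Under this identification,
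\[
\varepsilon^{j_\alpha}\sigma_\alpha=h_\alpha(z,\varepsilon/y)\,y^{j_\alpha}\ \longrightarrow\ h_\alpha(z,0)\,y^{j_\alpha}=s_\alpha|_\Theta\qquad(\varepsilon\to0),
\]
and the convergence holds for all derivatives as well.

Consider the matrix of Taylor coefficients of the functions $\varepsilon^{j_\alpha}\sigma_\alpha$ in these coordinates, of orders less than $m_0$ at $p_0(\varepsilon)$ and less than $m$ at the other points $p_i(\varepsilon)$. Its limit is injective by Proposition~\ref{prop_tangent}. So it is injective for small $\varepsilon\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_abelian}]
For very general $p_0,\dots,p_r$, Lemma~\ref{lem_jacobian} holds for all triples satisfying \eqref{eq_excess}. The class $N=\theta-\mu E_0-\lambda\sum_{i\geq1}E_i$ has $N^2=0$ and $N\cdot\theta=2$. Suppose that $N$ is not nef. Then it is big, by Lemma~\ref{lem_big}. The big cone is open, so the $\QQ$-divisor $\Theta-\mu'E_0-\lambda'\sum_{i\geq1}E_i$ is big for some rational $\mu'>\mu$ and $\lambda'>\lambda$. Its $n$-th multiple has a non-zero section for large and divisible $n$. This contradicts Lemma~\ref{lem_jacobian} with $m_0=n\mu'$ and $m=n\lambda'$.
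\end{proof}

\subsection{Trading points for genus}
The following degeneration is due to Ciliberto--Kouvidakis \cite{ck} and Ross \cite{ross}; see also \cite{fm}. We prove it in the form that we need.

\begin{lemma}
\label{lem_nodes}
Let $D$ be a smooth complex projective curve of any genus, and let $p_i,p_i'$, $1\leq i\leq s+k$, be $2(s+k)$ distinct points of $D$. Suppose that $g=g(D)+k\geq2$ and that $L_t-\sum_{i=1}^{s+k}E_i$ is nef on the blow-up of $D^{(2)}$ at the points $p_i+p_i'$. Then, for a very general curve $C$ of genus $g$, the class $L_t-\sum_{i=1}^sE_i$ is nef on the blow-up of $C^{(2)}$ at $s$ very general points.
\end{lemma}

\begin{proof}
Glue $p_i$ to $p_i'$ for each $i>s$. We get an irreducible stable curve $C_0$ of genus $g$. Choose a flat projective family $\mathcal C\to S$ over a smooth irreducible curve, with fiber $C_0$ over a point $0$ and with all other fibers smooth. After passing to an \'etale neighborhood of $0$, we may extend the points $p_i,p_i'$ with $i\leq s$ to disjoint sections, which we denote by the same letters.

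The threefold $\mathcal X=\mathcal C\times_S\mathcal C$ is integral, being flat over $S$ with integral generic fiber. Let $\mathcal Z\subset\mathcal X$ be the disjoint union of the relative diagonal and the sections $(p_i,p_i')$, $(p_i',p_i)$, $i\leq s$. Let $\mathcal Y$ be the blow-up of $\mathcal X$ along $\mathcal Z$, and let $\mathcal E$ be the inverse image of $\mathcal Z$, which is a Cartier divisor on $\mathcal Y$. Take a $\QQ$-Cartier divisor of relative degree one on $\mathcal C$, denote its two pull-backs to $\mathcal Y$ by $\mathcal F_1,\mathcal F_2$, and put
\[
\mathcal L=(t+1)(\mathcal F_1+\mathcal F_2)-\mathcal E.
\]
For $b\neq0$, the fiber $\mathcal Y_b$ is a double cover of the blow-up of $C_b^{(2)}$ at $s$ points, and $\mathcal L|_{\mathcal Y_b}$ is the pull-back of $L_t-\sum_{i=1}^sE_i$.

We claim that $\mathcal L$ is nef on $\mathcal Y_0$. The ideal of $\mathcal Z$ is locally generated by two elements, so the fibers of $\mathcal Y\to\mathcal X$ have dimension at most one. Over $C_0\times C_0$ this map is an isomorphism outside a finite set. Since $\mathcal Y_0$ is a Cartier divisor in an integral threefold, it has pure dimension two. Hence $\mathcal Y_0$ is irreducible.

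Near a node $\xi\eta=0$ of $C_0$, the diagonal of $C_0\times C_0$ has ideal $(\xi_1-\xi_2,\eta_1-\eta_2)$. This ideal becomes $(\xi_1-\xi_2)$ on the branch $\eta_1=\eta_2=0$, and it becomes $(\xi_1,\eta_2)$ on the branch $\eta_1=\xi_2=0$. The other two branches are symmetric. Therefore the inverse image of $\mathcal Z$ in $D\times D$ is the disjoint union of $\Delta$ and the reduced points $(p_i,p_i')$, $(p_i',p_i)$, $1\leq i\leq s+k$.

Let $Y$ be the blow-up of $D\times D$ at these points. The universal property of blowing up gives a morphism $Y\to\mathcal Y_0$, which is surjective because $\mathcal Y_0$ is irreducible. The pull-back of $\mathcal E$ is the sum of $\Delta$ and the exceptional curves. Thus the pull-back of $\mathcal L$ to $Y$ coincides with the pull-back of the nef class $L_t-\sum_{i=1}^{s+k}E_i$. This proves the claim.

By Lemma~\ref{lem_general}, $\mathcal L$ is nef on $\mathcal Y_b$ for some $b\neq0$. So the conclusion holds for one smooth curve of genus $g$ with $2s$ marked points. To finish, apply Lemma~\ref{lem_general} to a family over an irreducible base which contains all such marked curves.
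\end{proof}

\subsection{Proof of the theorem for symmetric squares}

\begin{proof}[Proof of Theorem~\ref{th_square}]
Put $t=\sqrt{g+s}$.

Suppose first that $5\leq g+s\leq8$. Let $r=g+s-2$, and take the tuned triple $(r,\lambda,\mu)$ of Example~\ref{ex_four}. Multiplying the class in Theorem~\ref{th_abelian} by $t-1$, we see that
\[
(t-1)\theta-(t-2)E_0-E_1-\dots-E_r
\]
is nef on the blow-up of the Jacobian of a very general curve $D$ of genus two at very general points $p_0,\dots,p_r$. Translations preserve $\theta$, so we may move $p_0$ to the origin. The other points remain very general, and hence correspond to $r$ disjoint pairs of distinct points of $D$. By \eqref{eq_LJ}, the class $L_t-\sum_{i=1}^rE_i$ is nef on the blow-up of $D^{(2)}$ at these pairs. Now apply Lemma~\ref{lem_nodes} with $k=g-2$.

In the remaining cases take $D=\PP^1$. Then $D^{(2)}=\PP^2$ and $L_t=tH$, where $H$ is the class of a line. On the blow-up of $\PP^2$ at $e$ very general points, the class $\sqrt e\,H-\sum_{i=1}^eE_i$ is nef for $e=4$ and for $e\geq9$. Indeed, for $e=4$ and $e=9$ it is the class of an irreducible conic or cubic of square zero. For $e\geq10$ it is nef by Nagata's inequality, proved in \cite{openai}; see also \cite{tevelev,bruce,ito}. Apply Lemma~\ref{lem_nodes} with $k=g$ to this class for $e=g+s$.
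\end{proof}

\section{Discussion}
\label{sec_discussion}

\subsection{The choice of the degeneration}

\begin{ex}
For $e=5,6,7,8$ general points of the plane, the least $t$ for which $tH-\sum E_i$ is nef equals $\frac52,\frac52,\frac83,\frac{17}6$, respectively. Each of these numbers exceeds $\sqrt e$, because of the $(-1)$-curves on the corresponding del Pezzo surface. So rational nodal curves cannot give \eqref{eq_main} through Lemma~\ref{lem_nodes} in these genera. Theorem~\ref{th_square} with $g=2$ shows that the obstruction disappears once two of the nodes are smoothed.
\end{ex}

\begin{rem}
The shape of the graph in Figure~\ref{fig_flow} matters. Suppose that $u$ were the only sink on a cycle attached to the rest of the graph at one vertex. Then both currents $a_u,b_u$ would be positive. With $a_u+b_u=\mu^2$, the triangle $T(a_u-k,b_u+k)$ would have width $\mu^2$ for $k=0$ and width greater than one for every other integer $k$. Its width would never be $\mu$. In Figure~\ref{fig_flow}, a part of the current passes through $u$ and leaves it towards $B$, which makes the width $\mu$ attainable.
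\end{rem}

\subsection{Related problems}
Pulling back $L_{\sqrt g}$, we find that $(\sqrt g+1)(f_1+f_2)-\Delta$ is nef on $C\times C$ for a very general curve of any genus $g\geq4$. For curves of large genus, Fulger and Murayama \cite[Question 1.3]{fm} ask about all the classes $af_1+bf_2-\Delta$ with $a>1$ and $(a-1)(b-1)=g$. For $a\neq b$ these classes do not descend to the symmetric square, and our argument does not apply to them.

{\bf Question}: are all these classes nef for a very general curve of genus five?

The curve constructed in Proposition~\ref{prop_tangent} depends on $(n,m_0,m)$. For this reason our proof excludes countably many subvarieties of the moduli space, and it says nothing about any particular curve over a number field.

{\bf Question}: is there a curve $C$ of genus five, defined over $\overline{\QQ}$, with $\tau(C)=\sqrt5$?

\end{document}
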